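\documentclass{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\M{\mathbb M}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cQ{\mathcal Q}
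\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\m{\mathfrak m}

\begin{document}

\title[The universal Shintani lifting]{The universal Shintani lifting and quadratic twists in varying weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We interpolate cycle integrals of modular forms, and hence square roots of central $L$-values, over a universal Galois deformation ring, with no hypothesis on the slope. We also prove that the first non-vanishing quadratic twist of a newform on $\Gamma_0(N)$ is bounded independently of the weight.
\end{abstract}

\maketitle

\section{Introduction}

Central values of $L$-functions are expected to vary $p$-adically with the underlying Galois representation. Most constructions confirming this begin with the choice of a non-zero eigenvalue of $U_p$. They therefore live on the eigencurve, which is a thin part of the deformation space. We show that cycle integrals along the closed geodesics in which $p$ is inert require no such choice.

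Shintani \cite{Sh} assembled the cycle integrals of a cusp form of weight $2k$ into a form of weight $k+1/2$. Its coefficients are square roots of products of twisted central values (see Kohnen \cite{Ko}). Hida \cite{Hi} and Stevens \cite{St} interpolated this correspondence in ordinary families, and Ramsey \cite{Ra} and Park \cite{Par} did so in families of finite slope. Over the whole deformation space, Nakamura \cite{Na} and Colmez--Wang \cite{CW} have interpolated Kato's zeta elements. These are cohomology classes related to the $L$-values themselves, and they give neither the square roots nor the individual cycle integrals.

To state a special case of our main result, fix a prime $p\geq5$ and an isomorphism $\C\simeq\bar\Q_p$. Let $\cO$ be the ring of integers of a finite extension $E$ of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$, and let $\omega$ be the mod $p$ cyclotomic character. Let $\bar\rho:G_\Q\to\GL_2(\F)$ satisfy the following conditions.
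\begin{itemize}
\item[(H1)] $\det\bar\rho=\omega$, and $\bar\rho$ is absolutely irreducible on $G_{\Q(\mu_p)}$.
\item[(H2)] The prime-to-$p$ conductor $N$ of $\bar\rho$ is square-free.
\item[(H3)] On $G_{\Q_p}$, either $\bar\rho$ is absolutely irreducible, or it is a non-split extension of two characters whose ratio is not $1$ or $\omega^{\pm1}$.
\end{itemize}
Let $R$ be the universal ring for deformations of $\bar\rho$ that are unramified outside $Np$ and have cyclotomic determinant. We say that a newform $f\in S_{2k}(\Gamma_0(N))$ \emph{lifts} $\bar\rho$ if $\ell^{1-k}a_\ell(f)$ reduces to $\tr\bar\rho(\Frob_\ell)$ for all primes $\ell\nmid Np$. The self-dual twist of its Galois representation then defines a point $\kappa_f:R\to\bar\Q_p$. For a fundamental discriminant $D$, put
\[\Lambda(f,D):=(2\pi)^{-k}(k-1)!\,L(f\otimes\chi_D,k).\]
Write $w_\ell(f)$ for the Atkin--Lehner signs of $f$, and $\nu(N)$ for the number of prime factors of $N$. Theorem \ref{main} and Corollary \ref{lifting} give the following

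\begin{thm}\label{thm-intro}
Assume {\rm(H1)--(H3)}, let $N$ be odd, and fix a sign $\pm$. For fundamental discriminants $D,D'$ of sign $\pm$ with $\bigl(\frac{DD'}p\bigr)=-1$, there are elements $\theta_D(|D'|)\in R$ with the following property. For every newform $f\in S_{2k}(\Gamma_0(N))$ lifting $\bar\rho$, of any weight with $(-1)^k=\pm1$ and of any slope, there is a period $\Omega_f\neq0$ such that
\[\kappa_f\bigl(\theta_D(|D'|)\bigr)^2=4^{\nu(N)}\sqrt{DD'}\cdot\frac{\Lambda(f,D)\Lambda(f,D')}{\Omega_f^2}\]
whenever $\bigl(\frac D\ell\bigr)=\bigl(\frac{D'}\ell\bigr)=w_\ell(f)$ for all $\ell\mid N$.
\end{thm}

The period $\Omega_f$ is a cycle integral of $f$ along a cycle which does not depend on $f$. The $\theta_D(m)$ are the coefficients of a series in $R[\![q]\!]$ interpolating Shintani lifts.

The method also applies to the problem of the first non-vanishing twist: given $f$, how small can $|D|$ be if $L(f\otimes\chi_D,k)\neq0$? For fixed level, the bounds known to us that hold for every newform grow like a power of $k$. They come from the valence formula in half-integral weight or from double Dirichlet series; see Hoffstein--Kontorovich \cite{HK}. We remove the dependence on the weight, with no condition on the level or on residual representations.

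\begin{thm}\label{thm-twist}
For every $N\geq1$ there is a constant $C(N)$ with the following property. For every $k\geq1$ and every newform $f\in S_{2k}(\Gamma_0(N))$, there is a fundamental discriminant $D$, prime to $N$, such that $|D|\leq C(N)$ and $L(f\otimes\chi_D,k)\neq0$.
\end{thm}

As in \cite{St}, we regard a cycle as a single object which can be paired with cohomology classes of all weights. In place of the ordinary projector we use the invariants of completed cohomology under the unramified non-split torus of $\GL_2(\Q_p)$. The cycles lie in the dual of these invariants. Under (H1)--(H3), the relevant eigenspaces of this dual are cyclic over $R$, which gives Theorem \ref{thm-intro}. In general the dual is noetherian, which gives Theorem \ref{thm-twist}. Both facts follow from a computation on the Bruhat--Tits tree, combined with known results on the $p$-adic Langlands correspondence.

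\section{Cycle integrals and forms of half-integral weight}

In this section $N$ is any positive integer prime to $p$, and $\Gamma:=\Gamma_0(N)$. Square roots of positive real numbers are taken positive, and are viewed in $\bar\Q_p$ through our fixed isomorphism.

\subsection{Toric cusp forms}
Let $P_k$ be the space of homogeneous polynomials of degree $2k-2$ in two variables, and let $V_k$ be its dual. We let $\GL_2$ act on $P_k$ by
\[(gP)(v):=\det(g)^{k-1}P(g^{-1}v).\]
The centre acts trivially, and the map $Q\mapsto Q^{k-1}$ from $P_2$ to $P_k$ is equivariant. To a quadratic form $Q=[a,b,c]$ of discriminant $\Delta_Q$ we attach the matrix $A_Q:=\smallmat{-b}{-2c}{2a}b$. Then $A_Q^2=\Delta_Q$ and $A_{gQ}=gA_Qg^{-1}$. Put $\eta:=\smallmat{-1}001$.

Fix a positive integer $u$ with $\bigl(\frac up\bigr)=-1$. Let $X$ be the compact space of quadratic forms over $\Z_p$ of discriminant $u$. Let $Q_0\in X$ be the form with matrix $A_0:=\smallmat0u10$, and set
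\[T:=\Z_p[A_0]^\times\subseteq\GL_2(\Z_p).\]
For $\xi\in X$, the ring $\Z_p[A_\xi]$ is the unramified quadratic extension of $\Z_p$, and $\Z_p^2$ is free of rank one over it. Hence $X=\GL_2(\Z_p)/T$. Since $\det T=\Z_p^\times$, the group $\SL_2(\Z_p)$ is transitive on $X$. Thus $\Gamma$ is transitive on the reduction $X_n$ of $X$ modulo $p^n$. Let $\Gamma_n\subseteq\Gamma$ be the stabilizer of the image of $Q_0$ in $X_n$. It has level $\Gamma_0(N)$ away from $p$ and non-split Cartan level at $p$.

We write $(F|g)(z)=\det(g)^k(cz+d)^{-2k}F(gz)$ in weight $2k$.

\begin{dfn}
A \emph{toric cusp form} of weight $2k$ is a family $F=(F_\xi)_{\xi\in X}$ of cusp forms of weight $2k$, depending only on $\xi$ modulo some power of $p$, such that $F_{\gamma\xi}|\gamma=F_\xi$ for all $\gamma\in\Gamma$. It has \emph{sign} $\epsilon\in\{\pm1\}$ if $F_{-\xi}=\epsilon(-1)^{k-1}F_\xi$ for all $\xi$.
\end{dfn}

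These are just the cusp forms on the groups $\Gamma_n$. A form $f\in S_{2k}(\Gamma)$ is a constant family, of sign $(-1)^{k-1}$. For a prime $\ell\nmid Np$, write $\Gamma\smallmat100\ell\Gamma=\coprod_i\Gamma g_i$ and put $(T_\ell F)_\xi:=\sum_iF_{g_i\xi}|g_i$. With this normalization, a newform $f$ has eigenvalue $\ell^{1-k}a_\ell(f)$.

Let $\cQ$ be the set of integral quadratic forms $Q$ with $\Delta_Q>0$ and $\bigl(\frac{\Delta_Q}p\bigr)=-1$. For $Q\in\cQ$, the number $(u/\Delta_Q)^{1/2}$ lies in $\Z_p^\times$, and we set
\[\bar Q:=(u/\Delta_Q)^{1/2}Q\in X.\]
The stabilizer of $Q$ in $\Gamma/\{\pm1\}$ is infinite cyclic. Let $\gamma_Q$ be its generator of the form $x+yA_Q$ with $x,y>0$. The \emph{cycle integrals} of $F$ are
\[I_F(Q):=\Delta_Q^{(1-k)/2}\int_{z_0}^{\gamma_Qz_0}F_{\bar Q}(z)Q(z,1)^{k-1}dz,\qquad
I_F^\pm(Q):=\frac{I_F(Q)\pm I_F(\eta Q)}2.\]
They do not depend on the point $z_0$ of the upper half-plane.

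\subsection{Kohnen's formulas}\label{sec-Kohnen}
Suppose in this subsection that $N$ is odd and square-free. Let $f\in S_{2k}(\Gamma)$ be a newform. Let $\sum c(m)q^m$ be the corresponding form of weight $k+1/2$ in Kohnen's plus space, scaled to have real coefficients. Let $D$ be a fundamental discriminant with $(-1)^kD>0$. We call an integer $m>0$ \emph{admissible} for $D$ if
\[\sgn(D)m\equiv0,1\bmod4\qquad\text{and}\qquad\Bigl(\frac{|D|m}p\Bigr)=-1.\]
For such $m$, let $\cQ(D,m)\subseteq\cQ$ be a set of representatives for the $\Gamma$-classes of forms $[a,b,c]$ of discriminant $|D|m$ with $N\mid a$. Let $\omega_D$ be the genus character, and put
\[S_f(D,m):=\sum_{Q\in\cQ(D,m)}\omega_D(Q)I_f(Q).\]
By \cite[Theorem 3]{Ko}, there is a constant $C_f\neq0$ such that
\begin{equation}\label{K1}
S_f(D,m)=C_f\cdot\frac{c(|D|)}{|D|^{(k-1)/2}}\cdot\frac{c(m)}{m^{(k-1)/2}}.
\end{equation}
Suppose that $D'=\sgn(D)m$ is also fundamental, and that $\bigl(\frac D\ell\bigr)=\bigl(\frac{D'}\ell\bigr)=w_\ell(f)$ for all $\ell\mid N$. Then \cite[Theorem 3 and Corollary 1]{Ko} give
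\begin{equation}\label{K2}
S_f(D,|D'|)^2=4^{\nu(N)}\sqrt{DD'}\,\Lambda(f,D)\Lambda(f,D').
\end{equation}
Since $\eta[a,b,c]=[-a,b,-c]$, we have $\omega_D(\eta Q)=\sgn(D)\omega_D(Q)$. Therefore
\begin{equation}\label{K3}
S_f(D,m)=\sum_{Q\in\cQ(D,m)}\omega_D(Q)I_f^\pm(Q),\qquad\text{where }\pm=\sgn(D).
\end{equation}

\subsection{Cycle integrals as values of cocycles}\label{sec-coh}
For a topological $\cO$-module $A$, let $C(X,A)$ be the module of continuous functions $X\to A$, and put
\[H(A):=H^1\bigl(\Gamma,C(X,A)\bigr).\]
This module carries the double coset operators $T_\ell$ for $\ell\nmid Np$, and two involutions
\[(\eta c)(\gamma)(\xi):=c(\eta\gamma\eta)(\eta\xi),\qquad(wc)(\gamma)(\xi):=c(\gamma)(-\xi).\]
All these operators commute. A superscript $\pm,\epsilon$ denotes the part on which $\eta=\pm1$ and $w=\epsilon$. Since $\gamma_Q$ fixes $\bar Q$, each $Q\in\cQ$ defines a map
\[\ev_Q:H(A)\longrightarrow A,\qquad c\longmapsto c(\gamma_Q)(\bar Q).\]
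From $\gamma_{\eta Q}=\eta\gamma_Q\eta$ we get $\ev_Q\circ\eta=\ev_{\eta Q}$.

We view the $\ev_Q$ as elements of the compact $\cO$-module
\[\M:=\Hom_\cO\bigl(H(E/\cO),E/\cO\bigr).\]
The $\Gamma$-invariant continuous functions on $X$ are constant. It follows that
\[H(\cO/\varpi^n)=H(E/\cO)[\varpi^n]\qquad\text{and}\qquad H(\cO)=\varprojlim H(\cO/\varpi^n).\]
Hence, if $\cO'$ is the ring of integers of a finite extension $E'$ of $E$,
\begin{equation}\label{duality}
H(\cO')=\Hom_\cO^{\rm cont}(\M,\cO'),\qquad H(E')=\Hom_\cO^{\rm cont}(\M,E').
\end{equation}

A toric cusp form $F$ of weight $2k$ defines the cocycle
\[\Phi_F(\gamma)(\xi):=\int_{z_0}^{\gamma z_0}F_\xi(z)\,\xi(z,1)^{k-1}dz.\]
Its values are locally polynomial functions of $\xi$. As $\Gamma$ is finitely generated, $\Phi_F$ gives a class in $H(E')$ for some finite extension $E'$ of $E$. The map $F\mapsto\Phi_F$ commutes with the $T_\ell$, and $w\Phi_F=\epsilon\Phi_F$ if $F$ has sign $\epsilon$. Putting $\Phi_F^\pm:=\frac12(\Phi_F\pm\eta\Phi_F)$ and using \eqref{duality}, we have
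\begin{equation}\label{ev}
\Phi_F(\ev_Q)=u^{(k-1)/2}I_F(Q),\qquad\Phi^\pm_F(\ev_Q)=u^{(k-1)/2}I_F^\pm(Q).
\end{equation}

\begin{lem}\label{nonzero}
If $F\neq0$, then $\Phi_F^+$ and $\Phi_F^-$ are both non-zero in $H(E')$.
\end{lem}

\begin{proof}
Suppose that $F_\xi$ depends only on $\xi$ modulo $p^n$. Let $\mathcal P\subseteq C(X,E')$ consist of the functions which, on each fibre of $X\to X_n$, have the form $\xi\mapsto\lambda(\xi^{k-1})$ with $\lambda\in V_k(E')$. The polynomials $\xi^{k-1}$, for $\xi$ in one fibre, span $P_k$, because their span is stable under an open subgroup of $\SL_2(\Z_p)$. So $\mathcal P\simeq\Ind_{\Gamma_n}^\Gamma V_k(E')$. In $H^1(\Gamma,\mathcal P)=H^1(\Gamma_n,V_k(E'))$, the class of $\Phi_F$ is holomorphic and that of $\eta\Phi_F$ is anti-holomorphic. By Eichler--Shimura, both $\Phi_F^\pm$ are non-zero there.

It remains to see that $H^1(\Gamma,\mathcal P)\to H(E')$ is injective. Suppose that a $\mathcal P$-valued cocycle is the coboundary of $h\in C(X,E')$. Then $\mathcal P+E'h$ is stable under $\Gamma$, and hence under its closure $\SL_2(\Z_p)$. Finite-dimensional continuous $E'$-representations of $\SL_2(\Z_p)$ are semisimple, since its Lie algebra is semisimple. So $h+\mathcal P$ contains an invariant function $h'$, and the cocycle is the coboundary of $h-h'\in\mathcal P$.
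\end{proof}

\begin{lem}\label{detect}
Let $c\in H(\F)$ satisfy $wc=\pm c$. If $\ev_Q(c)=0$ for all $Q\in\cQ$, then $c=0$.
\end{lem}

\begin{proof}
Represent $c$ by a cocycle with values in $C(X_n,\F)$, where $n\geq1$. By Shapiro's lemma, it is enough to show that the homomorphism
\[h:\Gamma_n\longrightarrow\F,\qquad h(\gamma):=c(\gamma)(Q_0),\]
is zero. The elements of $\Gamma_n$ which are scalar modulo $p$ form a proper subgroup, so the remaining elements generate $\Gamma_n$. Let $\gamma$ be one of the latter. Then $\gamma\equiv\alpha+\beta A_0\bmod p^n$ with $\beta$ a unit. In particular, the lower left entry of $\gamma$ is non-zero. Multiplying $\gamma$ by a power of $\smallmat1{p^n}01^p$, which does not change $h(\gamma)$, we may assume that $|\tr\gamma|>2$.

Let $Q$ be the integral form with $A_Q=2\gamma-\tr\gamma$. Then $\Delta_Q=(\tr\gamma)^2-4$ is positive and congruent to $4\beta^2u$ modulo $p^n$. So $Q\in\cQ$ and $\bar Q\equiv\pm Q_0\bmod p^n$. Moreover $\gamma=\pm\gamma_Q^m$ for some $m\in\Z$. Thus $h(\gamma)$ equals $m\ev_Q(c)$ or $m\ev_Q(wc)$, and both are zero.
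\end{proof}

\section{The universal Shintani lifting}

The role of Hida's control theorem will be played by a multiplicity one statement for $T$-invariant vectors in characteristic $p$. We begin with its local form.

\subsection{Toric vectors in characteristic $p$}
Let $w$ also denote the matrix $\smallmat{-1}001$, now viewed in $\GL_2(\Z_p)$. It normalizes $T$, and right translation by $w$ on $X=\GL_2(\Z_p)/T$ is the map $\xi\mapsto-\xi$. The group
\[\bar T:=T/\Z_p^\times\simeq\Z/(p+1)\times\Z_p\]
is procyclic, and $w$ acts on it by inversion. Fix a topological generator $t$ of $\bar T$. Let $B\subseteq\GL_2(\Q_p)$ be the upper triangular subgroup.

By \cite{BL} and \cite{Br}, an irreducible admissible $\bar\F_p$-representation of $\GL_2(\Q_p)$ is a character, a twist of the Steinberg representation, a principal series, or supersingular. Restrictions of such representations to Cartan subgroups were studied by Morra \cite{Mo}. We need to know the action of $w$, so we give a direct argument.

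\begin{prop}\label{local}
Let $\pi$ be a smooth $\bar\F_p$-representation of $\GL_2(\Q_p)$.
\begin{enumerate}
\item If $\pi=\Ind_B^{\GL_2(\Q_p)}(\psi_1\otimes\psi_2)$, then $\dim\pi^T\leq1$, and $w$ acts on $\pi^T$ by $\psi_1(-1)$.
\item If $\pi$ is irreducible and supersingular, then each eigenspace of $w$ on $\pi^T$ has dimension at most one.
\item If $\pi$ is admissible of finite length, then $\pi^T$ is finite-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\GL_2(\Q_p)=BT$, a $T$-invariant function in a principal series is determined by its value at $1$. This gives (1). For (3), we may assume that $\pi$ is irreducible and that $\Z_p^\times$ acts trivially. Given (1) and (2), only the twists of the Steinberg representation need comment. Each is the quotient of an induced representation by a character, and the snake lemma for $t-1$ gives $\dim\pi^T\leq2$.

We prove (2), again assuming that $\Z_p^\times$ acts trivially. By \cite{BL} and \cite{Br} there is an exact sequence
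\[0\longrightarrow J\overset{\cT}\longrightarrow J\longrightarrow\pi\longrightarrow0,\]
where $J$ is compactly induced from a twist $\sigma$ of $\operatorname{Sym}^r\bar\F_p^2$, with $0\leq r\leq p-1$, and $\cT$ is the Hecke operator. One may replace $r$ by $p-1-r$, after changing the twist, so we assume that $r>0$. As $-1$ acts trivially, $r$ is even.

Write $J=\bigoplus_v\sigma_v$, where $v=[L]$ runs over the vertices of the Bruhat--Tits tree. A neighbour $v'$ of $v$ determines a line in $L/pL$. Let $U_{v,v'}\subseteq\GL(L/pL)$ be the unipotent subgroup fixing this line. The operator $\cT$ is the sum, over ordered pairs of adjacent vertices, of maps of rank one
\[\sigma_v\twoheadrightarrow(\sigma_v)_{U_{v,v'}}\overset\sim\longrightarrow(\sigma_{v'})^{U_{v',v}}\hookrightarrow\sigma_{v'}.\]
For subgroups $U,U'$ of order $p$ in $\GL_2(\F_p)$, the spaces $\sigma^U$ and $\sigma_{U'}$ are lines. Taking $U$ upper triangular and $U'$ upper or lower triangular, we see that
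\begin{equation}\label{star}
\sigma^U\longrightarrow\sigma_{U'}\quad\text{is bijective if $U\neq U'$, and zero if $U=U'$.}
\end{equation}
The last assertion uses $r>0$.

Let $v_n$ be the class of the lattice $\Z_p\oplus p^n\Z_p$. Let $J_n$ be the sum of the $\sigma_v$ over the sphere of radius $n$ about $v_0$. Write $\cT=\cT^++\cT^-$ with $\cT^\pm J_n\subseteq J_{n\pm1}$. For $n\geq1$, the stabilizer of $v_n$ in $T$ is $\Z_p^\times(1+p^n\Z_pA_0)$. It has index $(p+1)p^{n-1}$, so $T$ is transitive on the sphere. This stabilizer acts on $\sigma_{v_n}$ through $U_n:=U_{v_n,v_{n-1}}$. Hence
\[J_n^T\simeq(\sigma_{v_n})^{U_n}\qquad\text{and}\qquad C_n:=J_n/(t-1)J_n\simeq(\sigma_{v_n})_{U_n}\qquad(n\geq1)\]
are lines. The element $w$ fixes every $v_n$. Since $r$ is even, it acts on the highest and lowest weight lines of $\sigma$ by the same sign $s$. So it acts by $s$ on $J_n^T$ and on $C_n$ for all $n\geq1$.

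Consider first the invariants. By \eqref{star}, $\cT^+:J_n^T\to J_{n+1}^T$ is bijective for $n\geq1$. It is injective for $n=0$, because $\cT$ is injective. It follows that $J^T/\cT J^T$ is spanned by the first non-zero $J_n^T$, which is a line on which $w$ acts by $s$.

Consider next the coinvariants, with $C_0:=J_0/(t-1)J_0$. By \eqref{star}, $\cT^+:C_n\to C_{n+1}$ is zero for all $n\geq0$, and $\cT^-:C_n\to C_{n-1}$ is bijective for $n\geq2$. The map $\cT^-:C_1\to C_0$ is surjective, because $\cT^-J_1$ is a non-zero $\GL_2(\Z_p)$-stable subspace of $J_0=\sigma$. So the kernel of $\cT$ on $J/(t-1)J$ is $C_0\oplus\ker(C_1\to C_0)$. This is again a line on which $w$ acts by $s$.

The snake lemma for $t-1$ gives an exact sequence
\[0\longrightarrow J^T/\cT J^T\longrightarrow\pi^T\overset\partial\longrightarrow\bigl(J/(t-1)J\bigr)[\cT].\]
If $x\in J$ lifts a vector of $\pi^T$ and $(t-1)x=\cT y$, then $\partial x$ is the class of $y$. Now
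\[(t-1)wx=w(t^{-1}-1)x=-\cT wt^{-1}y,\]
so $\partial w=-w\partial$. Thus $\pi^T$ has a subspace of dimension at most one on which $w=s$, and the quotient has dimension at most one, with $w=-s$.
\end{proof}

\subsection{The deformation ring}
For the rest of this section we assume (H1)--(H3), and $N$ is the conductor of $\bar\rho$. For $\ell\nmid Np$, let $t_\ell\in R$ be the trace of $\Frob_\ell$ in the universal deformation. The $t_\ell$ generate $R$ topologically as an $\cO$-algebra \cite{Ca}. Let $\m$ be the maximal ideal of the polynomial ring $\cO[T_\ell:\ell\nmid Np]$ defined by $T_\ell\mapsto\tr\bar\rho(\Frob_\ell)$.

We have $H(E/\cO)=\varinjlim H^1(\Gamma_n,E/\cO)$. This is a union of finite Hecke modules, so its localization at $\m$ is a direct summand. We write $\M_\m$ for the corresponding direct factor of $\M$.

Since $p\geq5$, we have $H^1(\Gamma_n,E/\cO)=H^1(\Gamma_n,\cO)\otimes E/\cO$. The systems of eigenvalues in $H^1(\Gamma_n,\cO)_\m$ belong to cusp forms of weight two. Their central character is trivial, because $T$ contains $\Z_p^\times$. By \cite{Ca}, the Hecke algebra of $H^1(\Gamma_n,\cO)_\m$ is therefore a quotient of $R$, with $t_\ell\mapsto T_\ell$. This makes $\M_\m$ a compact $R$-module.

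We say that a toric eigenform $F$ for the $T_\ell$ \emph{lifts} $\bar\rho$ if its eigenvalues reduce to the $\tr\bar\rho(\Frob_\ell)$. The self-dual twist of the Galois representation of $F$ then gives a homomorphism $\kappa_F:R\to\bar\Q_p$ with $T_\ell F=\kappa_F(t_\ell)F$.

\subsection{A control theorem without $U_p$}
Consider the mod $p$ completed cohomology of the modular curve of tame level $\Gamma_1(N)$:
\[\widetilde H:=H^1\bigl(\Gamma_1(N),C(\GL_2(\Z_p),\bar\F_p)\bigr).\]
It carries commuting actions of $G_\Q$, of $\GL_2(\Q_p)$ and of the Hecke operators, and complex conjugation acts as $\eta$. Let $\widetilde H[\m]$ be the subspace killed by $\m$ on which the central Hecke operators act trivially.

We use the following form of local-global compatibility, originally due to Emerton \cite{Em3}. Under (H1)--(H3), it is the reduction modulo the maximal ideal of the theorem of \cite[\S7]{CEGGPS}; the local representations that appear are described in \cite{Pas}.

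\begin{thm}\label{LGC}
The space $\widetilde H[\m]$ is the tensor product of an odd two-dimensional representation of $G_\Q$ and a representation $\pi$ of $\GL_2(\Q_p)$. If $\bar\rho$ is absolutely irreducible on $G_{\Q_p}$, then $\pi$ is irreducible and supersingular. Otherwise $\pi$ has length two, with constituents
\[\Ind_B^{\GL_2(\Q_p)}(\chi_1\otimes\chi_2\omega^{-1})\qquad\text{and}\qquad\Ind_B^{\GL_2(\Q_p)}(\chi_2\otimes\chi_1\omega^{-1})\]
for some characters $\chi_1,\chi_2$ of $\Q_p^\times$.
\end{thm}

\begin{prop}\label{control}
For each pair of signs $\pm,\epsilon$ there is a form $Q_1\in\cQ$ such that the image of $\ev_{Q_1}$ generates the $R$-module $\M_\m^{\pm,\epsilon}$.
\end{prop}

\begin{proof}
We first show that $H(\F)[\m]^{\pm,\epsilon}$ has dimension at most one. Pull-back along $\GL_2(\Z_p)\to X$ and restriction to $\Gamma_1(N)$ give a map
\[H(\F)[\m]\otimes_\F\bar\F_p\longrightarrow\widetilde H[\m]^T\]
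commuting with $\eta$ and $w$. A class in its kernel corresponds, for some $n$, to a homomorphism on $\Gamma_n$ which is trivial on $\Gamma(Np^n)$. For $\ell\equiv1\bmod Np^n$, the operator $T_\ell$ acts on such a class by $\ell+1$. If the class were non-zero, then by Chebotarev's theorem $\bar\rho$ would be unipotent on $G_{\Q(\mu_{Np^n})}$. Its restriction to this normal subgroup is semisimple, so it would be trivial, and $\bar\rho$ would have abelian image. This contradicts (H1), so the map is injective.

By Theorem \ref{LGC}, each eigenspace of $\eta$ on $\widetilde H[\m]$ is isomorphic to $\pi$. So it is enough to show that each eigenspace of $w$ on $\pi^T$ has dimension at most one. In the supersingular case this is Proposition \ref{local}(2). In the other case we may assume that $-1\in T$ acts trivially on $\pi$, so that $\chi_1(-1)\chi_2(-1)=\omega(-1)=-1$. By Proposition \ref{local}(1), each constituent contributes at most a line, and $w$ acts on these lines by the opposite signs $\chi_1(-1)$ and $\chi_2(-1)$.

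The space $H(\F)[\m]^{\pm,\epsilon}$ is dual to $\M_\m^{\pm,\epsilon}\otimes_R\F$. If it is non-zero, Lemma \ref{detect} provides $Q_1\in\cQ$ such that $\ev_{Q_1}$ does not vanish on it. If it is zero, take any $Q_1$. In both cases the image of $\ev_{Q_1}$ spans $\M_\m^{\pm,\epsilon}\otimes_R\F$, and we conclude by Nakayama's lemma for compact modules.
\end{proof}

\subsection{Interpolation}
We can now prove our main result. It covers eigenforms of every even weight on the groups $\Gamma_n$, including those which are supercuspidal at $p$.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)} and fix signs $\pm,\epsilon$. There exist a form $Q_1\in\cQ$ and elements $\mathbf I^{\pm,\epsilon}(Q)\in R$, for $Q\in\cQ$, such that every toric eigenform $F\neq0$ of sign $\epsilon$ which lifts $\bar\rho$ has the following properties:
\begin{enumerate}
\item $\Omega_F^\pm:=I_F^\pm(Q_1)$ is non-zero.
\item For all $Q\in\cQ$,
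\[\kappa_F\bigl(\mathbf I^{\pm,\epsilon}(Q)\bigr)=I_F^\pm(Q)/\Omega_F^\pm.\]
\end{enumerate}
\end{thm}

\begin{proof}
Take $Q_1$ as in Proposition \ref{control}, and choose $\mathbf I^{\pm,\epsilon}(Q)\in R$ such that
\[\ev_Q=\mathbf I^{\pm,\epsilon}(Q)\cdot\ev_{Q_1}\qquad\text{in }\M_\m^{\pm,\epsilon}.\]
By \eqref{duality} and Lemma \ref{nonzero}, $\Phi_F^\pm$ is a non-zero continuous map $\M\to E'$. It is an eigenvector of $\eta$, $w$ and the $T_\ell$, with eigenvalues $\pm1$, $\epsilon$ and $\kappa_F(t_\ell)$. It therefore factors through $\M_\m^{\pm,\epsilon}$. As the $t_\ell$ generate $R$ topologically, we have
\[\Phi_F^\pm(ax)=\kappa_F(a)\Phi_F^\pm(x)\qquad\text{for all }a\in R,\ x\in\M_\m^{\pm,\epsilon}.\]
In particular $\Phi_F^\pm$ cannot vanish on the generator $\ev_{Q_1}$. Both statements now follow from \eqref{ev}.
\end{proof}

\begin{dfn}
Let $N$ be odd and let $D$ be a fundamental discriminant prime to $p$. Put $\pm:=\sgn(D)$ and $\epsilon:=-\sgn(D)$. The \emph{$D$-th universal Shintani lift} is the series
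\[\Theta_D:=\sum_m\theta_D(m)q^m\in R[\![q]\!],\qquad\theta_D(m):=\sum_{Q\in\cQ(D,m)}\omega_D(Q)\,\mathbf I^{\pm,\epsilon}(Q),\]
where $m$ runs over the integers admissible for $D$.
\end{dfn}

\begin{cor}\label{lifting}
Let $f\in S_{2k}(\Gamma)$ be a newform lifting $\bar\rho$, with $(-1)^kD>0$. In the notation of \S\ref{sec-Kohnen}, we have $\kappa_f(\theta_D(m))=S_f(D,m)/\Omega_f^\pm$, and
\[\kappa_f(\Theta_D)=\frac{C_f\,c(|D|)}{\Omega_f^\pm\,|D|^{(k-1)/2}}\sum_{m\text{ \rm admissible}}\frac{c(m)}{m^{(k-1)/2}}\,q^m.\]
\end{cor}

\begin{proof}
The sign of $f$ is $(-1)^{k-1}=\epsilon$. Combine Theorem \ref{main} with \eqref{K3} and \eqref{K1}.
\end{proof}

Theorem \ref{thm-intro} follows from this corollary and \eqref{K2}, with $\Omega_f:=\Omega_f^\pm$.

\begin{cor}\label{congruence}
Let $F,F'$ be toric eigenforms of the same sign lifting $\bar\rho$. Suppose that their eigenvalues are congruent modulo an ideal $\mathfrak a$ in the ring of integers of a finite extension of $E$. Then
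\[I_F^\pm(Q)/\Omega_F^\pm\equiv I_{F'}^\pm(Q)/\Omega_{F'}^\pm\bmod\mathfrak a\qquad\text{for all }Q\in\cQ.\]
\end{cor}

\begin{proof}
The maps $\kappa_F$ and $\kappa_{F'}$ agree modulo $\mathfrak a$ on the $t_\ell$, and hence on $R$.
\end{proof}

\begin{rmk}
Corollary \ref{congruence} makes congruences descend to the admissible coefficients of Shintani lifts, whatever the slopes, in the spirit of the question studied by Koblitz \cite{Kob}. For instance, if the right-hand side in Theorem \ref{thm-intro} is a $p$-adic unit for one $f$, then it is a unit for every $f$ to which that formula applies. We do not claim that $\Theta_D$ is non-zero modulo the maximal ideal of $R$.
\end{rmk}

\begin{rmk}
The splitting of $\pi^T$ by $w$ resembles the local sign decomposition of $H^1(\Q_p,\rho)$ found by Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. We do not use their result.
\end{rmk}

\section{Quadratic twists in varying weight}

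We now let $N$ be arbitrary, choose any prime $p\geq5$ not dividing $N$, and drop all hypotheses on Galois representations. Cyclicity is replaced by finite generation.

\subsection{Finiteness over the Bernstein centre}
Put $G:=\PGL_2$ and $K:=G(\Z_p)$, and let
\[\widehat H(A):=H^1\bigl(\Gamma,C(K,A)\bigr).\]
This is the completed cohomology of $G$ of tame level $\Gamma_0(N)$. The action of $K$ by right translation extends to an action of $G(\Q_p)$ commuting with the $T_\ell$, and $\widehat H(E/\cO)$ is a smooth admissible representation \cite{Em1}.

For $A=E/\cO$, the sequence
\[0\longrightarrow C(X,A)\longrightarrow C(K,A)\overset{t-1}\longrightarrow C(K,A)\longrightarrow0\]
is exact. Indeed, $K\simeq X\times\bar T$ as a right $\bar T$-space, and if a function on $\bar T$ has period $d$ and is killed by $p^n$, then its partial sums have period $dp^n$. So $H(A)\to\widehat H(A)^T$ is surjective, and its kernel is the cokernel of $t-1$ on $C(K,A)^\Gamma$. The latter module consists of the functions on the two cosets of $\operatorname{PSL}_2(\Z_p)$ in $K$, which $t$ interchanges. Hence each $T_\ell$ acts on the kernel by $\ell+1$. Dually,
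\begin{equation}\label{Mprime}
\M':=\Hom_\cO\bigl(\widehat H(E/\cO)^T,E/\cO\bigr)\subseteq\M,\qquad(T_\ell-\ell-1)\M\subseteq\M'.
\end{equation}
As in \eqref{duality}, we have $\widehat H(\cO)^T=\Hom_\cO^{\rm cont}(\M',\cO)$.

\begin{prop}\label{noetherian}
After enlarging $E$, there is a commutative noetherian $\cO$-algebra $\cZ$ acting on $\widehat H(E/\cO)$, commuting with $G(\Q_p)$ and with the $T_\ell$, such that $\M'$ is a finitely generated $\cZ$-module.
\end{prop}

\begin{proof}
We recall the facts needed. A smooth admissible representation of $G(\Q_p)$ on a torsion $\cO$-module is a union of subrepresentations of finite length \cite[Theorem 2.3.8]{Em2}. The category of such unions is a product of blocks $\mathfrak B$. Each block is anti-equivalent to the category of compact modules over a ring $E_{\mathfrak B}$. If $\mathfrak B$ contains an absolutely irreducible representation, then its centre $Z_{\mathfrak B}$ is a complete noetherian local ring with finite residue field, and $E_{\mathfrak B}$ is a finite $Z_{\mathfrak B}$-module. This is due to Pa\v{s}k\=unas \cite{Pas}; see also \cite[Theorem 1.1]{PT}.

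By admissibility, the socle of $\widehat H(E/\cO)$ has finite length. Enlarge $E$ so that its constituents are absolutely irreducible. Only finitely many blocks then occur in $\widehat H(E/\cO)$, and we let $\cZ$ be the product of their centres. It commutes with every $G(\Q_p)$-endomorphism, and in particular with the $T_\ell$.

Let $\mathfrak r$ be the Jacobson radical of $\cZ$, and put $\Pi:=\widehat H(E/\cO)[\mathfrak r]$. Since the socle of $\Pi$ has finite length, the compact modules corresponding to $\Pi$ are finitely generated over the rings $E_{\mathfrak B}$. They are killed by $\mathfrak r$, so they are finite. Therefore $\Pi$ has finite length, and $\Pi^T$ is finite by Proposition \ref{local}(3). As $\Pi^T$ is dual to $\M'/\mathfrak r\M'$, Nakayama's lemma completes the proof.
\end{proof}

Let $f\in S_{2k}(\Gamma)$ be a newform. Its eigenspace for the $T_\ell$ in $H^1(\Gamma,V_k(\C))$ is spanned by the Eichler--Shimura class of $f$ and by the complex conjugate of this class. Let
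\[W_f\subseteq\widehat H(\cO)^T\otimes_\cO\bar\Q_p=\Hom^{\rm cont}_\cO(\M',\cO)\otimes_\cO\bar\Q_p\]
be the image of this eigenspace under the map induced by $\lambda\mapsto\bigl(\xi\mapsto\lambda(\xi^{k-1})\bigr)$. It contains the restriction of $\Phi_f$ to $\M'$.

\begin{lem}\label{stable}
The space $W_f$ is stable under $\cZ$.
\end{lem}

\begin{proof}
A cocycle $\phi$ with values in $V_k$ and a polynomial $P\in P_k$ define the cocycle $\gamma\mapsto\bigl(g\mapsto\phi(\gamma)(gP)\bigr)$, with values in functions on $K$. This gives a Hecke equivariant map
\[H^1\bigl(\Gamma,V_k(\bar\Q_p)\bigr)\longrightarrow\Hom_K\bigl(P_k,\widehat H(\cO)\otimes_\cO\bar\Q_p\bigr).\]
It is obtained by taking $K$-invariants in the edge map of Emerton's spectral sequence \cite[Corollary 2.2.18]{Em1}. It is an isomorphism, because the completed $H^0$ is finite-dimensional and finite-dimensional $\mathfrak{sl}_2$-modules have no cohomology in degrees $1$ and $2$.

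The algebra $\cZ$ acts on the right-hand side and commutes with the $T_\ell$, so it preserves the $f$-eigenspace. The space $W_f$ is the image of that eigenspace under evaluation at $Q_0^{k-1}\in P_k$, which is $\cZ$-linear.
\end{proof}

\subsection{Test cycles}
We attach to each newform a combination of cycles which detects it, and which controls the same two twists in every weight.

\begin{prop}\label{test}
Let $f$ be a newform on $\Gamma$. There exist fundamental discriminants $D,D'$ prime to $N$, forms $Q_1,\dots,Q_h\in\cQ$ and integers $n_1,\dots,n_h$ with the following properties:
\begin{enumerate}
\item $\sum_in_iI_f(Q_i)\neq0$.
\item If $f'$ is a newform on $\Gamma$, of any weight, and $\sum_in_iI_{f'}(Q_i)\neq0$, then $\Lambda(f',D)\Lambda(f',D')\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $D\equiv1\bmod8N$ and $\sgn(D)$ is the root number of $f$, then $f\otimes\chi_D$ has root number $+1$. By \cite[Theorem B]{FH}, a family of quadratic twists defined by finitely many local conditions contains a twist with non-zero central value as soon as it contains one with root number $+1$. So we may choose two such discriminants $D,D'$ with
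\[\Bigl(\frac Dp\Bigr)=1,\qquad\Bigl(\frac{D'}p\Bigr)=-1,\qquad\Lambda(f,D)\Lambda(f,D')\neq0.\]
In the real quadratic field $\Q(\sqrt{DD'})$, the prime $p$ is inert and all primes dividing $N$ split. Let $S\subseteq G$ be the torus defined by an embedding of this field in $M_2(\Q)$, and let $\chi:=\chi_D\circ\det$, a character of $S(\Q)\backslash S(\A)$.

Let $\pi=\bigotimes\pi_v$ be the automorphic representation of $G(\A)$ attached to a newform $f'$, and consider the functional
\[\mathcal L(\varphi):=\int_{S(\Q)\backslash S(\A)}\varphi(s)\chi(s)\,ds,\qquad\varphi\in\pi.\]
By Waldspurger \cite{Wa}, the spaces $\Hom_{S(\Q_v)}(\pi_v,\chi_v)$ have dimension at most one, with equality if $S$ splits at $v$ or if $\pi_v$ is a principal series. Moreover, $\mathcal L\neq0$ if and only if all these spaces are non-zero and $\Lambda(f',D)\Lambda(f',D')\neq0$. In particular, $\mathcal L\neq0$ for $f'=f$.

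Let $U\subseteq G(\widehat\Z)$ be the level $\Gamma_0(N)$ subgroup, so that $G(\Q)\backslash G(\A)/U=\Gamma\backslash G(\R)^+$. Let $\varphi_{f'}$ be the function $g\mapsto(f'|g)(i)$ on this quotient. Choose $g_\infty\in G(\R)^+$ such that $g_\infty^{-1}S(\R)g_\infty$ is diagonal, and $g_p\in G(\Q_p)$ such that $g_p^{-1}S(\Q_p)g_p\subseteq K$.

Take $f'=f$, of weight $2k$. The local functional at $\infty$ is non-zero on the $g_\infty$-translate of the lowest weight vector: in the Kirillov model its value is $\int_0^\infty y^ke^{-2\pi y}dy/y$. The local functional at $p$ is non-zero on the $g_p$-translate of the spherical vector: since $\chi_p$ is trivial, it is the functional invariant under $g_pKg_p^{-1}$. Finally, the translates of the new vector span $\bigotimes_{v\nmid p\infty}\pi_v$. So we can complete $g_\infty,g_p$ to an element $g\in G(\A)$ such that
\[\mathcal L(g\varphi_f)\neq0.\]

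It remains to express $\mathcal L(g\varphi_{f'})$ through cycle integrals, for $f'$ of any weight $2k'$. Choose a compact open subgroup $U'$ of $S(\A^\infty)$ on which $\chi$ is trivial and such that $g^{-1}U'g\subseteq U$. The compact group $S(\Q)\backslash S(\A)$ is a finite union of cosets $s_iS(\R)^+U'$, all of the same volume. Choose $\gamma_i\in G(\Q)$ with $\gamma_is_ig\in h_iU$, where $h_i\in G(\R)^+$. The mean of $\varphi_{f'}(sg)$ over the $i$-th coset is the mean of $\varphi_{f'}$ over the closed orbit
\[\Bigl\{\Gamma h_i\smallmat y001:y>0\Bigr\}.\]

The rational torus $\gamma_iS\gamma_i^{-1}$ is the stabilizer of a primitive integral form $Q_i$. We fix the sign of $Q_i$ by requiring that $h_i^{-1}Q_i=\bigl[0,-\Delta_{Q_i}^{1/2},0\bigr]$. This torus is unramified and non-split at $p$, and its $\Q_p$-points lie in $K$. So $A_{Q_i}$ generates the maximal order of $\Q_p[A_{Q_i}]$, and $Q_i\in\cQ$. The substitution $z=h_i(\sqrt{-1}\,y)$ gives
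\[I_{f'}(Q_i)=(-1)^{k'-1}(\sqrt{-1})^{k'}\int\varphi_{f'}\Bigl(h_i\smallmat y001\Bigr)\frac{dy}y,\]
where the integral is taken once around the closed orbit. The lengths $l_i$ of these orbits are rational multiples of the regulator of $\Q(\sqrt{DD'})$. Hence there are integers $n_i$, proportional to $\chi(s_i)/l_i$ and independent of $f'$, such that $\mathcal L(g\varphi_{f'})$ is a non-zero constant times $\sum_in_iI_{f'}(Q_i)$. This proves (1), and (2) follows from Waldspurger's theorem.
\end{proof}

\subsection{The uniform bound}

\begin{proof}[Proof of Theorem \ref{thm-twist}]
Fix a prime $\ell\nmid Np$. For each newform $f$ on $\Gamma$, of any weight, choose data as in Proposition \ref{test}, and write $D_f$ for the first of the two discriminants. By \eqref{Mprime},
\[y_f:=(T_\ell-\ell-1)\sum_in_i\ev_{Q_i}\]
belongs to $\M'$. If $f'$ is a newform of weight $2k'$, then \eqref{ev} gives
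\begin{equation}\label{pairing}
\Phi_{f'}(y_f)=\bigl(\ell^{1-k'}a_\ell(f')-\ell-1\bigr)\,u^{(k'-1)/2}\sum_in_iI_{f'}(Q_i).
\end{equation}
The first factor is non-zero, because $|\ell^{1-k'}a_\ell(f')|\leq2\sqrt\ell$. The other generator of $W_{f'}$ takes the complex conjugate value on $y_f$.

By Proposition \ref{noetherian}, the $\cZ$-submodule of $\M'$ generated by all the $y_f$ is generated by finitely many of them, say $y_{f_1},\dots,y_{f_r}$. Put
\[C(N):=\max_{1\leq j\leq r}|D_{f_j}|.\]
Let $f$ be any newform on $\Gamma$, and suppose that $\Lambda(f,D_{f_j})=0$ for all $j$. By Proposition \ref{test}(2) and \eqref{pairing}, every element of $W_f$ vanishes on $y_{f_1},\dots,y_{f_r}$. By Lemma \ref{stable}, every element of $W_f$ then vanishes on the $\cZ$-module that they generate. This module contains $y_f$, so $\Phi_f(y_f)=0$. By \eqref{pairing}, this contradicts Proposition \ref{test}(1).
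\end{proof}

\begin{rmk}
The constant $C(N)$ comes from the ascending chain condition. The proof gives no way to compute it, and says nothing about its growth with $N$.
\end{rmk}

\begin{rmk}
For $N$ odd and square-free, one can run the same argument with the sums $S_f(D,|D'|)$ as test cycles, using \eqref{K2} and \cite{FH}. By \eqref{K1}, every newform in Kohnen's plus space of level $4N$ then has a non-zero Fourier coefficient whose index is bounded independently of the weight.
\end{rmk}

\end{document}
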